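\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bs}{\mathbin{\natural}}

\title{Convergence of embedding calculus for topological $4$-manifolds}
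\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that embedding calculus converges for locally flat embeddings of $2$-handlebodies in a topological $4$-manifold when the exterior is simply connected with connected boundary, provided that the ambient manifold is spin or the exterior is not. We deduce that it computes all higher homotopy groups of the homeomorphism group of every compact simply connected spin $4$-manifold $X$ with boundary $S^3$. In particular, $\pi_j\Homeo_\partial(X)$ agrees with $H^2(X;\pi_{j+2}\Top(4))$ up to finitely generated groups. The main ingredient is a multiple disjunction theorem for discs, with any number of parameters, which we derive from Freedman's unparametrized theorem.
\end{abstract}

\maketitle

\section{Introduction}

The embedding calculus of Goodwillie, Klein and Weiss \cite{Wei99,GW99,GK15} approximates a space of embeddings by a tower built from configuration spaces. Its quadratic stage gives the Dax isomorphism. Lin--Xie--Zhang \cite{LXZ26} recently established the Dax isomorphism for arcs in topological $4$-manifolds, with a view to isotopy problems in the topological category. Arcs enter such problems through the light bulb trick: a disc with a dual sphere in the boundary can be traded for a loop of arcs \cite{Gab21,KT24,CK26}.

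For surfaces without such a sphere, and for homeomorphisms, much less is known. The mapping class group of a simply connected topological $4$-manifold was determined in \cite{Fre82,Per86,Qui86,GGHKP,OP25}, but those methods stop at $\pi_0$. The convergence theorem of embedding calculus requires codimension at least three. Krannich--Kupers \cite{KK24b} improved it and proved a topological version, in dimensions at least five. For smooth $4$-manifolds, convergence is false by Knudsen--Kupers \cite{KnK}. In this article, we show that it holds for simply connected topological $4$-manifolds under a condition on $w_2$. Thus families of surfaces and of homeomorphisms are determined, in all degrees, by configurations of framed points.

All manifolds are oriented and topological unless stated otherwise. Let $X$ be a compact $4$-manifold. Let $P\subset X$ be a compact locally flat codimension-zero submanifold that meets $\partial X$ in a possibly empty $3$-dimensional submanifold $\partial_0P$. The \emph{exterior} of $P$ is the closure of $X\setminus P$. We call $P$ a \emph{$k$-handlebody} if it is built from a collar of $\partial_0P$ by handles of index at most $k$.

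Let $\Emb(P,X)$ be the simplicial set of locally flat embeddings that agree with the inclusion near $\partial_0P$ and send the rest of $P$ into the interior. Let $\Emb^{sc}(P,X)$ be the union of the components with simply connected exterior. Set
\[
T_k\Emb(P,X)=\holim_{U}\Emb(U,X),\qquad T_\infty\Emb(P,X)=\holim_k T_k\Emb(P,X),
\]
where $U\subset P$ ranges over disjoint unions of an open collar of $\partial_0P$ and at most $k$ open balls. Each $\Emb(U,X)$ is equivalent to a configuration space of points with frames in the topological tangent bundle. We refer to \cite{Wei99,KK24b} for the formal properties of this tower.

Let $\Homeo_\partial(X)$ be the simplicial group of homeomorphisms that are the identity near $\partial X$. The main results are the following.

\begin{Theorem}\label{thm_homeo}
Let $X$ be a compact simply connected spin $4$-manifold with boundary $S^3$. Let $P\subset X$ be a copy of $X$, pushed into the interior away from a $3$-ball $\partial_0P\subset\partial X$. Then the restriction map
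\[
\Homeo_\partial(X)\to T_\infty\Emb(P,X)
\]
is injective on $\pi_0$ and an isomorphism on $\pi_j$ for all $j\ge1$.
\end{Theorem}

\begin{Theorem}\label{thm_emb}
Let $P\subset X$ be a $2$-handlebody whose exterior $N$ is simply connected and has connected non-empty boundary. Assume that $X$ is spin or that $N$ is not spin. Then the homotopy fiber of
\[
\Emb^{sc}(P,X)\to T_\infty\Emb(P,X)
\]
over the inclusion is weakly contractible.
\end{Theorem}

The manifold $X$ need not be smoothable. The layers of these towers do not become highly connected, but convergence still has a finiteness consequence. Write $\Top(4)=\Homeo(\bR^4)$.

\begin{Corollary}\label{cor_finite}
Let $X$ be as in Theorem \ref{thm_homeo}, and fix a trivialization of its tangent microbundle. For every $j\ge1$, the topological derivative induces a homomorphism
\[
\pi_j\Homeo_\partial(X)\to H^2(X;\pi_{j+2}\Top(4))
\]
with finitely generated kernel and cokernel. If $M$ is a closed simply connected spin $4$-manifold, then $\pi_1\Homeo(M)$ and $\pi_2\Homeo(M)$ are finitely generated.
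\end{Corollary}

By contrast, $\pi_1\Diff(K3)$ is not finitely generated \cite{Bar23}.

\begin{remark}
Theorem \ref{thm_emb} applies to a tubular neighborhood of any closed connected locally flat surface that has simply connected complement in a closed $4$-manifold and is not characteristic. For smooth $P$ and $X$, the smooth tower is pulled back from the topological tower along the first stage \cite{KK24b}. So the theorem also identifies what the smooth tower computes in this situation: topological embeddings with a linear refinement of their derivative.
\end{remark}

\begin{remark}
We do not claim surjectivity on $\pi_0$. We also do not treat a spin exterior in a non-spin manifold. In particular, the analogue of Theorem \ref{thm_homeo} for punctured $\mathbb{CP}^2$ is left open. The hypothesis on $w_2$ is the counterpart of the condition on tangential $2$-types in \cite{KK24a,KK24b}.
\end{remark}

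The proof has three steps. In Section \ref{sec_disjunction}, we show that attaching $r$ collections of $2$-handles gives a cube of classifying spaces whose total cofiber has no homology below degree $2r/3$. A simpler argument gives the slope $1/2$, and the improvement comes from Freedman's Whitney discs. Since $S^2\times S^2$ has two $2$-handles, any slope greater than $1/2$ implies that the homeomorphism group of a manifold can be recovered from those of its stabilizations. We prove this in Section \ref{sec_stabilization}. In Section \ref{sec_parallel}, we show that the failure of convergence is killed by stabilization, and hence vanishes. Section \ref{sec_main} proves the main theorems.

Several ideas are borrowed. Section \ref{sec_disjunction} uses Casson's finger moves \cite{Cas86} and a bad simplex argument as in \cite{HV17}. The treatment of Whitney discs as new surfaces to be made disjoint comes from the theory of Whitney towers \cite{ST14}. Section \ref{sec_stabilization} is modeled on the Koszul resolutions in the stable representation theory of orthogonal groups \cite{SS15}. Resolutions by parallel handles appear in \cite{GRW23}, and the use of $3$-handles to compare $2$-handles is inspired by \cite{KK24a}.

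\section{Multiple disjunction for discs}\label{sec_disjunction}

We call a $4$-manifold \emph{simple} if it is compact and simply connected and has connected non-empty boundary. Let $\Homeo_0(X)$ be the identity component of $\Homeo_\partial(X)$, and let
\[
B(X)=B\Homeo_0(X).
\]
This is a simply connected pointed space. Extension by the identity makes it functorial for codimension-zero embeddings, and isotopic embeddings induce homotopic maps. A homology class is \emph{even} if its self-intersection number is even. If $h_1,h_2,\dots$ are disjoint collections of handles attached to $N$, we write $N\cup h_J$ for the result of attaching those with index in $J$.

The goal of this section is the following estimate.

\begin{Proposition}\label{prop_disjunction}
Let $N$ be simple. Let $X$ be obtained from $N$ by attaching disjoint non-empty collections $h_1,\dots,h_r$ of $2$-handles, with $n$ handles in total. Assume that intersection with the cocores maps the even classes of $H_2(X)$ onto $\bZ^n$. Then the total homotopy cofiber of the cube
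\[
J\mapsto B(N\cup h_J),\qquad J\subset\{1,\dots,r\},
\]
has trivial reduced homology in degrees less than $2r/3$.
\end{Proposition}

\subsection{Results from the literature}
We use topological transversality, normal bundles and smoothing theorems from \cite[Chapters 8, 9]{FQ90}, and isotopy extension from \cite{EK71}. A \emph{spanning class} for a knot $c\subset\partial X$ is a class in $H_2(X,c)$ with boundary $[c]$. Spanning classes for the components of a framed link have well-defined intersection and self-intersection numbers. We need four further results, in which $X$ is compact and simply connected.

\begin{enumerate}
\item[(F1)] Suppose that spanning classes for an $n$-component framed link have all intersection and self-intersection numbers zero, and that pairing with them maps the even classes of $H_2(X)$ onto $\bZ^n$. Then they are represented by disjoint framed locally flat discs with simply connected complement \cite[Corollary 5.1B]{FQ90}, \cite{PRT}.
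\item[(F2)] If $X$ is simple, then the isotopy class of $f\in\Homeo_\partial(X)$ is determined by its variation $H_2(X,\partial X)\to H_2(X)$, $x\mapsto x-f(x)$ \cite[Theorem A]{OP25}.
\item[(F3)] If $X$ is simple, then two systems of disjoint framed discs that have simply connected complements and are homotopic relative to the boundary are related by an element of $\Homeo_0(X)$. Indeed, they are concordant with simply connected complement by \cite[Theorem 10.5A]{FQ90}; the obstruction there, and the correction in \cite{Sto93}, vanish when $\pi_1X=1$. The $h$-cobordism theorem then gives a homeomorphism with trivial variation, and (F2) applies.
\item[(F4)] The map $B\Homeo_0(X)^\delta\to B\Homeo_0(X)$ is a homology equivalence, where $\delta$ denotes the underlying discrete group. This is the theorem of Mather, Thurston and McDuff \cite{Mat71,Thu74,McD80}. In particular, the group of compactly supported homeomorphisms of $\bR^4$ is perfect.
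\end{enumerate}

We record a consequence of (F2). If $N\subset X$ are simple and $H_2(N)\to H_2(X)$ is split injective, then
\begin{equation}\label{eqn_injective}
\pi_0\Homeo_\partial(N)\to\pi_0\Homeo_\partial(X)\quad\text{is injective.}
\end{equation}
This is because the variation in $X$ is the variation in $N$, composed with the surjection $H^2(X)\to H^2(N)$ and the injection $H_2(N)\to H_2(X)$. The hypothesis holds when $X$ is obtained from $N$ by attaching $2$-handles.

\subsection{Complexes of disc systems}
Let $X$ be compact and simply connected. A \emph{coloring} of $X$ consists of the following data:
\begin{itemize}
\item disjoint non-empty framed links $L_1,\dots,L_r\subset\partial X$, called the \emph{colors}, each declared to be \emph{heavy} or \emph{light};
\item a subgroup $T\subset H_2(X)$ that pairs trivially with $H_2(X)$;
\item a spanning class $\delta_c$ for each component $c$ of a heavy color.
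\end{itemize}
Let $n_h$ and $n_l$ be the numbers of heavy and light components. We require:
\begin{enumerate}
\item[(C1)] $\delta_c\cdot\delta_{c'}=0$ and $T\cdot\delta_c=0$ for all heavy $c,c'$, and pairing with the $\delta_c$ maps the even classes onto $\bZ^{n_h}$.
\item[(C2)] Every light component has an even spanning class, and pairing with spanning classes of the light components maps $T$ onto $\bZ^{n_l}$.
\end{enumerate}
The pairing in (C2) does not depend on the choice of spanning classes. Elements of $T$ are even. Hence, for any choice of light spanning classes, the even classes map onto $\bZ^{n_h+n_l}$. We refer to this property as \emph{independence}.

Fix a germ of a collar for each framed link. A \emph{system of color $i$} is a germ, along the core discs, of an embedding $\bigsqcup D^2\times\bR^2\to X$ that extends the given germ along $L_i$, such that the cores have simply connected complement. If the color is heavy, we also require the disc bounded by $c$ to lie in $\delta_c+T$. Systems of every color exist by (F1). For a light color, one first adds elements of $T$ to even spanning classes to make their intersection numbers zero.

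Let $\cA$ be the simplicial complex whose simplices are sets of systems of distinct colors, such that the cores are transverse, have no triple points, and their union has simply connected complement. Let $\cD\subset\cA$ be the subcomplex of simplices with disjoint cores. We use augmented chain complexes $C(-)$, \emph{graded by the number of vertices}. The empty simplex thus has degree zero.

\begin{Lemma}\label{lem_acyclic}
The complex $C(\cA)$ has no homology in degrees less than $r$.
\end{Lemma}

\begin{proof}
We first show that for each finite subcomplex $\cL\subset\cA$ with no vertex of color $i$, there is a vertex $K$ of color $i$ with $K*\cL\subset\cA$.

Let $Z_1,\dots,Z_m$ be the core discs of the vertices of $\cL$. They need not be transverse to each other. Call a point of their union \emph{regular} if all the $Z_j$ through it coincide near it. The frontier of $Z_j\cap Z_{j'}$ is nowhere dense in $Z_j$, so by invariance of domain the regular points are open and dense in each $Z_j$. Take any system $K$ of color $i$. Make it transverse to $Z_1,Z_2,\dots$ in turn, relative to the intersections already arranged, and each time slide the new intersections along $Z_j$ to regular points. Then $K$ meets $\bigcup Z_j$ transversely at regular points.

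Let $\sigma$ be a simplex of $\cL$, and let $\Pi$ be the fundamental group of the complement of $\sigma\cup K$. Since $\sigma$ and $K$ separately have simply connected complements, $\Pi$ is generated by finitely many based meridians of $K$, and also by finitely many based meridians of $\sigma$. A finger move of $K$ across $\sigma$ divides $\Pi$ by the commutator of two such meridians, and every pair can be realized \cite{Cas86}. So finitely many finger moves make $\Pi$ abelian. It is then trivial, since independence implies $H_1(\Pi)=0$. We choose the finger arcs to end at regular points and otherwise to miss $\bigcup Z_j$. For any other simplex $\sigma'$, each move then changes $\sigma'\cup K$ by an isotopy or a finger move, which preserves simple connectivity of the complement. Treating the simplices one at a time proves the claim.

Now let $z$ be a cycle. Choose $K$ of color $1$ as above, for the subcomplex of the support of $z$ spanned by the other colors. Coning with $K$ shows that $z$ is homologous to the cycle obtained by deleting the simplices without color $1$, and replacing each remaining simplex $K'*\sigma$ by $(K'-K)*\sigma$. Repeat this for the colors $2,\dots,r$. The result involves only simplices containing every color, so it is zero if $z$ has degree less than $r$.
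\end{proof}

Let $\sigma$ be a simplex of $\cA$, and let $X_\sigma$ be the exterior of a regular neighborhood of its cores. We identify the interior of $X_\sigma$ with the complement of the cores in the interior of $X$. The colors not used by $\sigma$ form a coloring of $X_\sigma$, as follows.

The image of $H_2(X_\sigma)\to H_2(X)$ is the annihilator of the discs of $\sigma$. Similarly, a spanning class lifts to $X_\sigma$ if and only if it pairs trivially with these discs. Let $T_\sigma$ be the preimage of $T$. Each remaining class $\delta_c$ pairs trivially with the heavy discs of $\sigma$. After adding an element of $T$, it also pairs trivially with the light ones, and so lifts to $X_\sigma$. The lift is unique modulo $T_\sigma$. An even spanning class of a light component lifts after adding an even class, by independence. Intersection numbers can be computed in $X$, so (C1) and (C2) hold in $X_\sigma$.

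Write $\cD_\sigma$ for the complex of disjoint systems in $X_\sigma$. Its simplices are exactly the $\rho$ such that $\sigma*\rho\in\cA$ and each vertex of $\rho$ is disjoint from all other vertices of $\sigma*\rho$.

\subsection{A vanishing theorem}
Let $G$ be a discrete group with $\Homeo_0(X)^\delta\subset G\subset\Homeo_\partial(X)^\delta$ that preserves each coset $\delta_c+T$. Then $G$ acts on $\cA$ and $\cD$. Since vertices are germs, the stabilizer $G_\sigma$ consists of the elements that are the identity near the cores of $\sigma$. It is a group of the same kind for $X_\sigma$. Define
\[
\cH_q(G,\cD)=H_q(G;C(\cD)),
\]
and likewise for other complexes. Give each heavy color weight $2/3$ and each light color weight $1/3$. Let $w$ be the sum of the weights.

\begin{Lemma}\label{lem_vanishing}
We have $\cH_q(G,\cD)=0$ for $q<w$.
\end{Lemma}

\begin{proof}
We use induction on the number $r$ of colors, for all $X$, all colorings and all $G$. The case $r=0$ is trivial. Fix $q<w$. Since $w\le r$, Lemma \ref{lem_acyclic} gives $\cH_q(G,\cA)=0$. It therefore suffices to show that the boundary map
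\begin{equation}\label{eqn_boundary}
H_{q+1}(G;C(\cA)/C(\cD))\to\cH_q(G,\cD)
\end{equation}
is zero.

Call a vertex of a simplex \emph{bad} if it intersects another vertex of that simplex. Let $\cA_n$ consist of the simplices with at most $n$ bad vertices, so $\cA_1=\cD$. By Shapiro's lemma,
\[
H_{q+1}(G;C(\cA_n)/C(\cA_{n-1}))\cong\bigoplus_{\sigma}\cH_{q+1-n}(G_\sigma,\cD_\sigma),
\]
where $\sigma$ runs over the orbits of simplices with $n$ vertices, all of them bad. Let $w(\sigma)$ be the weight of the colors of $\sigma$. By induction, the summand of $\sigma$ vanishes if $w(\sigma)\le n-1$. This inequality holds for $n\ge3$. It also holds for $n=2$, unless both colors are heavy.

It remains to consider an edge $\sigma=\{K,K'\}$ with heavy vertices. On the summand of $\sigma$, the boundary map is induced, up to sign, by the chain map $x\mapsto(K'-K)*x$. We must show that this induces zero as a map
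\begin{equation}\label{eqn_edge}
\cH_{q-1}(G_\sigma,\cD_\sigma)\to\cH_q(G,\cD).
\end{equation}

\bigskip
{\bf The Whitney color.} By (C1), each disc of $K$ has intersection number zero with each disc of $K'$. Pair the intersection points by disjoint Whitney circles, and choose along each circle a collar of a prospective Whitney disc. With the Whitney framing, this gives a framed link in $\partial X_\sigma$.

We may assume that each component has an even spanning class in $X_\sigma$. Indeed, the intersections of a spanning surface with $K\cup K'$ can be removed by adding even classes, and a boundary twist of the collar changes the parity of its self-intersection number \cite[Section 1.3]{FQ90}. Take the Clifford torus at one corner of each Whitney circle. These tori represent elements of $T_\sigma$. They are dual to the new link and pair trivially with the old colors. So we may add this link to the coloring of $X_\sigma$ as one new light color. A system $\omega$ of this color is a set of disjoint framed Whitney discs for $K$ and $K'$.

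Let $\cD_\sigma^+$ be the complex for the enlarged coloring. It has $r-1$ colors and weight
\[
w-\tfrac43+\tfrac13=w-1.
\]
By induction, $\cH_{q-1}(G_\sigma,\cD_\sigma^+)=0$. The quotient $C(\cD_\sigma^+)/C(\cD_\sigma)$ is the sum, over all $\omega$, of the chain complexes of the links $\cD_{\sigma,\omega}$, shifted by one. The long exact sequence shows that
\[
\bigoplus_\omega\cH_{q-1}(G_{\sigma,\omega},\cD_{\sigma,\omega})\to\cH_{q-1}(G_\sigma,\cD_\sigma)
\]
is surjective, where $G_{\sigma,\omega}$ is the stabilizer of $\omega$ in $G_\sigma$. So it suffices to evaluate \eqref{eqn_edge} on a class coming from one such summand.

\bigskip
{\bf The Whitney move.} This class involves finitely many group elements and simplices. Hence it comes from some $z\in\cH_{q-1}(\Gamma,\cL)$, where $O\subset X$ is a small neighborhood of the Whitney discs consisting of disjoint open balls, $\Gamma\subset G_{\sigma,\omega}$ is the subgroup that is the identity on $O$, and $\cL\subset\cD_{\sigma,\omega}$ is spanned by the systems missing $\overline O$.

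Let $\Lambda\subset G$ be the group of homeomorphisms with compact support in $O$. The Whitney moves give $\lambda\in\Lambda$ with $\lambda K\cap K'=\emptyset$. For $\rho\in\cL$, the complement of $\lambda K\cup K'\cup\rho$ has the same fundamental group as the complement of $K\cup K'\cup\omega\cup\rho$, which is trivial. So $\{\lambda K,K'\}*\cL\subset\cD$, and $\Gamma$ fixes this edge. It follows that $(K'-\lambda K)*z=0$ in $\cH_q(G,\cD)$.

Finally, $\Lambda\times\Gamma$ acts on the join of the discrete orbit $\Lambda K$ with $\cL$, which is a subcomplex of $\cD$. The class $(\lambda K-K)*z$ is the image of the product of $z$ with $[\lambda K-K]\in\cH_1(\Lambda,\Lambda K)$. The last group is a quotient of $H_1(\Lambda)$, so it vanishes by (F4). Adding the two classes gives $(K'-K)*z=0$. Hence \eqref{eqn_edge} and \eqref{eqn_boundary} are zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_disjunction}]
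Let $K_i$ be the system of cocores of $h_i$. Take their boundaries as heavy colors, their classes as the $\delta_c$, and $T=0$. Let $G=\Homeo_0(X)^\delta$. By (F3), $G$ acts transitively on the simplices of $\cD$ with a given set $I$ of colors. Let $J$ be the complement of $I$. By \eqref{eqn_injective}, the stabilizer of $\{K_i\}_{i\in I}$ is the discrete group underlying the identity component of the compactly supported homeomorphisms of
\[
\operatorname{int}X\setminus\textstyle\bigcup_{i\in I}K_i\;\cong\;\operatorname{int}(N\cup h_J).
\]
By Shapiro's lemma and (F4), the reduced homology of the total cofiber is $\cH_*(G,\cD)$. Now apply Lemma \ref{lem_vanishing}.
\end{proof}

\section{Descent along stabilization}\label{sec_stabilization}

Let $\Phi$ be a diagram of pointed spaces or spectra, indexed by the finite subsets $J\subset\{1,2,\dots\}$. Let $\tfib_c\Phi$ be the total homotopy fiber of its restriction to the subsets of $\{1,\dots,c\}$. There are fiber sequences
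\begin{equation}\label{eqn_tower}
\tfib_{c+1}\Phi\to\tfib_c\Phi\to\tfib_c\Phi(-\cup\{c+1\}).
\end{equation}
We say that $\Phi$ \emph{satisfies descent} if
\[
\holim_c\tfib_c\Phi\;\simeq\;\fib\Big(\Phi(\emptyset)\to\holim_{J\neq\emptyset}\Phi(J)\Big)
\]
is weakly contractible. All fibers are homotopy fibers over the base point. We use three formal facts.

\begin{enumerate}
\item[(D1)] Diagrams satisfying descent are closed under homotopy limits. If the fiber and the base of a fiber sequence of diagrams satisfy descent, then so does the total space.
\item[(D2)] If the second map in \eqref{eqn_tower} has a left homotopy inverse for every $c$, then $\Phi$ satisfies descent. Indeed, the first map is then null-homotopic.
\item[(D3)] If $\Phi$ satisfies descent and the second map in \eqref{eqn_tower} is null-homotopic for every $c$, then $\Phi(\emptyset)$ is weakly contractible. Indeed, the first map then has a section, so $\Phi(\emptyset)$ is a homotopy retract of the limit.
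\end{enumerate}

Let $W^m$ be the connected sum of $m$ copies of $S^2\times S^2$, with an open ball removed. Fix positive integers $m_1,m_2,\dots$ and disjoint $3$-balls $\beta_1,\beta_2,\dots$ in $\partial N$. Let $N\bs W_J$ be the boundary sum of $N$ with $W^{m_j}$ along $\beta_j$, for all $j\in J$. The main result of this section is the following.

\begin{Proposition}\label{prop_stabilization}
If $N$ is simple, then $J\mapsto B(N\bs W_J)$ satisfies descent.
\end{Proposition}

The manifold $W^{m_j}$ is obtained from $D^4$ by attaching two collections $a$ and $b$ of $2$-handles, each along a $0$-framed unlink. Either collection on its own can be canceled by $3$-handles. Consider the poset
\[
\mathcal P=\{0,a,b,a',b',ab\},\qquad 0<a<a',\quad 0<b<b',\quad a,b<ab.
\]
Assign to its elements the manifolds $D^4$, $D^4\cup a$, $D^4\cup b$, the two results of cancellation, and $W^{m_j}$. The inclusions for $0<a'$ and $0<b'$ are isotopy equivalences. Let $\mathcal P^\infty$ be the poset of sequences in $\mathcal P$ that are eventually $0$. Taking boundary sums along the $\beta_j$ gives a diagram $p\mapsto N_p$ on $\mathcal P^\infty$. The subposet $\{0,a,b,ab\}^\infty$ is an infinite cube, with two directions for each $j$.

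Call a diagram $\Phi$ of spectra on $\mathcal P^\infty$ \emph{admissible} if it inverts $0<a'$ and $0<b'$ in each coordinate, and if the total cofiber of each $n$-dimensional face of the infinite cube has no homotopy in degrees less than $2n/3$. This includes $n=0$.

The diagram $\Sigma^\infty B(N_p)$ is admissible by Proposition \ref{prop_disjunction}. Its hypothesis holds because the cocores have dual spheres of square zero.

\begin{Lemma}\label{lem_smash}
Admissible diagrams are closed under homotopy colimits, smash products with connective spectra, and pointwise smash products.
\end{Lemma}

\begin{proof}
Only the last assertion needs an argument. For a vertex $S$ of a finite cube and a spectrum $E$, let $F_S(E)$ be the cube that equals $E$ at the vertices above $S$ and zero elsewhere. Every cube has a finite filtration with layers $F_S(E_S)$, where $E_S$ is the total cofiber of the face below $S$. If $E$ has no homotopy below degree $2|S|/3$, then all faces of $F_S(E)$ satisfy the required estimate. The assertion now follows from
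\[
F_S(E)\wedge F_{S'}(E')\simeq F_{S\cup S'}(E\wedge E').\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem_koszul}
If $\Phi$ is admissible, then its restriction to $\{0,ab\}^\infty$ satisfies descent.
\end{Lemma}

\begin{proof}
Consider the $j$-th coordinate, and use subscripts for its value. Let $I_j\Phi$ be the fiber of $\Phi_0\to\Phi_{ab}$. Let $\Phi_\cup$ be the homotopy pushout of $\Phi_a\leftarrow\Phi_0\to\Phi_b$, and let $Q_j\Phi$ be the cofiber of $\Phi_\cup\to\Phi_{ab}$. The map $\Phi_0\to\Phi_\cup$ has the retraction
\[
\Phi_\cup\to\Phi_{a'}\cup_{\Phi_0}\Phi_{b'}\simeq\Phi_0.
\]
Therefore $I_j\Phi\to\Phi_0$ factors as
\[
I_j\Phi\to\Sigma^{-1}Q_j\Phi\to\Phi_\cup\to\Phi_0,
\]
naturally in all other coordinates.

We have $\tfib_c\Phi=I_1\cdots I_c\Phi$, with the remaining coordinates set to $0$. So the map $\tfib_{c+d}\Phi\to\tfib_c\Phi$ factors through
\[
I_1\cdots I_c\,\Sigma^{-d}Q_{c+1}\cdots Q_{c+d}\Phi.
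\]
Here $Q_{c+1}\cdots Q_{c+d}\Phi$ is the total cofiber of a face of dimension $2d$. Hence the displayed spectrum has no homotopy in degrees less than
\[
\tfrac43d-d-c=\tfrac13d-c.
\]
For fixed $c$, this tends to infinity with $d$. Each tower of homotopy groups $\{\pi_q\tfib_c\Phi\}_c$ is thus pro-zero, and the homotopy limit is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_stabilization}]
A simply connected pointed space $Y$ is naturally the limit of the Goodwillie tower of the identity. The layers are $\Omega^\infty(\partial_n\wedge Y^{\wedge n})_{h\Sigma_n}$, where $\partial_n$ is a finite spectrum with an action of $\Sigma_n$ \cite{Joh95,Goo03}. For $Y=B(N_p)$, each layer is $\Omega^\infty$ of a shift of an admissible diagram, by Lemma \ref{lem_smash}. So each layer satisfies descent by Lemma \ref{lem_koszul}, and the result follows from (D1).
\end{proof}

\section{Descent along parallel $2$-handles}\label{sec_parallel}

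Let $N$ be simple, and let $\tau=D^2\times S^1\subset\partial N$ be a parametrized solid torus. Choose disjoint discs $d_1,d_2,\dots$ in the interior of $D^2$. From now on, $h_j$ denotes the $2$-handle $d_j\times D^2$, attached to $N$ along $d_j\times S^1$.

\begin{Proposition}\label{prop_parallel}
If the framed core of $\tau$ has an even spanning class in $N$, then $J\mapsto B(N\cup h_J)$ satisfies descent.
\end{Proposition}

We first need two facts about embedding calculus. Write
\[
E(P,X)=\fib\big(\Emb^{sc}(P,X)\to T_\infty\Emb(P,X)\big)
\]
for the error term, where $X$ is simply connected. If $P$ is a $1$-handlebody, then $\Emb^{sc}(P,X)=\Emb(P,X)$ by general position.

Suppose that $P$ is a handlebody, and choose disjoint parallel cocores, indexed by $j\ge1$, in one of its last handles. Let $P_J$ be obtained by removing neighborhoods of those with $j\in J$. Since $T_k$ is polynomial of degree at most $k$ \cite{Wei99}, we have $\tfib_cT_k\Emb(P_J,X)\simeq*$ for $c>k$. So $T_\infty\Emb(P_J,X)$ satisfies descent. This gives the following principle.

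\begin{enumerate}
\item[(D4)] If $J\mapsto\Emb^{sc}(P_J,X)$ satisfies descent and $E(P_J,X)\simeq*$ for all $J\ne\emptyset$, then $E(P,X)\simeq*$.
\end{enumerate}

\begin{Lemma}\label{lem_arcs}
If $X$ is simply connected and $P\subset X$ is a $1$-handlebody, then $E(P,X)\simeq*$.
\end{Lemma}

\begin{proof}
We use induction on the number of $1$-handles. If there are none, the statement follows from the definition of the tower. Otherwise, cut one $1$-handle as above. For $J\neq\emptyset$, the manifold $P_J$ has fewer $1$-handles. By (D4), it suffices to show that the connectivity of $\tfib_c\Emb(P_J,X)$ tends to infinity.

By isotopy extension, this space is the total fiber of the cube $I\mapsto\Emb(Q_I,Y)$. Here $Y$ is the exterior of $P_{\{1,\dots,c\}}$, the $Q_1,\dots,Q_c$ are the removed thickened arcs, and $Q_I$ is the union of those with index in $I$. Delete a point from $\partial Y$, and smooth $Y$ so that the $Q_i$ are smooth \cite[Section 8.2]{FQ90}. This is the device used in \cite{LXZ26}. Let $\alpha_i$ be the core of $Q_i$. For $c\ge2$, we show that our total fiber is equivalent to that of the cube $I\mapsto\Emb^{sm}(\alpha_I,Y)$ of smooth arcs. The latter cube is $(c-1)$-cartesian by \cite{GK15}, so this finishes the proof.

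Model $\Emb(Q_1,Y)$ by the space of embeddings of $[0,1]\times\bR^3$ that are standard on $\{0,1\}\times\bR^3$, with the compact-open topology. For $I\subset\{2,\dots,c\}$, let
\[
Z_I\subset\Emb(Q_1,Y)\times\Emb^{sm}(\alpha_I,Y)
\]
be the open set of pairs $(e,g)$ such that $g$ misses $e([0,1]\times D^3)$. The projection to the second factor is a fibration, with fiber equivalent to $\Emb(Q_1,Y\setminus Q_I)$.

The projection to the first factor is a microfibration. Fix $e_0$, and let $e$ lie in a small neighborhood $O$ of $e_0$. Then
\[
e_0([0,1]\times0)\subset e([0,1]\times D^3)\subset e_0([0,1]\times2D^3)\subset e([0,1]\times3D^3).
\]
For the complements of these sets, the composite of two consecutive inclusions is a topological isotopy equivalence. So each of the three inclusions is an equivalence on all configuration spaces, and hence also on configuration spaces with unit tangent vectors. By smooth convergence \cite{GW99,GK15}, each is an equivalence on $\Emb^{sm}(\alpha_I,-)$. Therefore
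\[
Z_I|_O\to O\times\Emb^{sm}\big(\alpha_I,Y\setminus e_0([0,1]\times0)\big)
\]
is a fiberwise weak equivalence from a microfibration to a fibration. By \cite[Theorem 1.3]{Rap17}, such a map is a weak equivalence, and this holds over every open subset of $O$. So the first projection is a quasifibration.

Computing the fiber of the inclusion of $Z_I$ into the product in two ways, we obtain equivalences, natural in $I$,
\begin{multline*}
\fib\big(\Emb(Q_1,Y\setminus Q_I)\to\Emb(Q_1,Y)\big)\\
\simeq\fib\big(\Emb^{sm}(\alpha_I,Y\setminus Q_1)\to\Emb^{sm}(\alpha_I,Y)\big).
\end{multline*}
Taking total fibers over $I\subset\{2,\dots,c\}$ and using isotopy extension gives the required equivalence.
\end{proof}

\begin{Lemma}\label{lem_target}
Let $Y$ be simply connected, and let $P\subset Y$. Let $Y_J$ be obtained by attaching to $Y$ disjoint collections of $2$-handles, indexed by $j\in J$, away from $\partial_0P$. Then $J\mapsto T_\infty\Emb(P,Y_J)$ satisfies descent.
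\end{Lemma}

\begin{proof}
By (D1), it suffices to treat the spaces $\Emb(U,Y_J)$ in the definition of the tower. Forgetting one ball at a time, these are built by fiber sequences from the constant diagram $\Top(4)$ and the diagrams $Y_J\setminus F$, with $F\subset Y$ finite. The attaching circles are null-homotopic in $Y\setminus F$. So the inclusion $Y_J\setminus F\to Y_{J\cup\{c+1\}}\setminus F$ has a retraction that is natural in $J$, and (D2) applies.
\end{proof}

We now study the obstruction to Proposition \ref{prop_parallel},
\[
R(N)=\fib\Big(B(N)\to\holim_{J\ne\emptyset}B(N\cup h_J)\Big).
\]
It is functorial for embeddings that are the identity near $\tau$. A \emph{monomorphism} is a map that is a weak equivalence onto a union of path components.

\begin{Lemma}\label{lem_R}
Let $N$ be simple.
\begin{enumerate}
\item If a simple manifold $N'$ is obtained from $N$ by attaching $3$-handles away from $\tau$, then $R(N)\to R(N')$ is a monomorphism.
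\item If $h_0$ is a $2$-handle attached along a framed parallel of the core of $\tau$, just outside $\tau$, then $R(N\cup h_0)\simeq*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $Q\subset N'$ be the union of the $3$-handles, viewed as thickened arcs. By Lemmas \ref{lem_arcs} and \ref{lem_target}, the diagram $\Emb(Q,N'\cup h_J)$ satisfies descent. Let $\widetilde E_J$ be the fiber of $B(N\cup h_J)\to B(N'\cup h_J)$. Isotopy extension gives a fiber sequence
\[
\Gamma_J\to\widetilde E_J\to\Emb(Q,N'\cup h_J),
\]
where $\Gamma_J$ is a subgroup of the discrete group $\pi_0\Homeo_\partial(N\cup h_J)$. The map $\Gamma_\emptyset\to\Gamma_{\{1\}}$ is injective by \eqref{eqn_injective}. So $\Gamma_J$ satisfies descent, and hence so does $\widetilde E_J$.

Write $L(N)=\holim_{J\ne\emptyset}B(N\cup h_J)$. We have shown that
\[
B(N)\to B(N')\times^h_{L(N')}L(N)
\]
has contractible fiber over the base point. Its source is connected, so it is a monomorphism. Taking fibers over the base point of $L(N)$ proves (1).

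(2) Write $h_0=d_0\times D^2$, where $d_0$ lies just outside $D^2$. Join $d_0$ to $d_{c+1}$ by a band missing $d_1,\dots,d_c$. The product of this band with $D^2$ is a $3$-handle that cancels $h_{c+1}$, naturally in $J\subset\{1,\dots,c\}$. Now apply (D2).
\end{proof}

Fix $c\ge0$, the balls $\beta_1,\dots,\beta_c\subset\partial N\setminus\tau$, and the integers $m_1,\dots,m_c$. We call $\tau\sqcup\beta_1\sqcup\dots\sqcup\beta_c$ the \emph{marking}, and set
\[
F(N)=\tfib_c\big(J\mapsto R(N\bs W_J)\big).
\]
This is a functor on simple marked manifolds and embeddings that are the identity near the marking. Both parts of Lemma \ref{lem_R} hold for $F$, with handles attached away from the marking.

\begin{Lemma}\label{lem_stable}
If the framed core of $\tau$ has an even spanning class in $N$, then there exists $m$ such that $F(N)\to F(N\bs W^m)$ is null-homotopic. Here the sum is taken away from the marking.
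\end{Lemma}

\begin{proof}
If some stabilization $N\to N\bs W^{m}$ factors up to isotopy through a simple marked manifold $N'$, then it suffices to prove the lemma for $N'$. We use this twice.

First, $N$ becomes smoothable after taking the sum with copies of $S^2\times S^2$ and at most one $E_8$ manifold \cite[Section 8.6]{FQ90}. The punctured $E_8$ manifold embeds in $W^8$ by \cite{Fre82}. So we may assume that $N$ is smooth. It is then built from a collar of the marking by handles of index $1$, $2$ and $3$. Second, the cocores of the $3$-handles are parallel to the boundary, since $N$ is simple. So the identity of $N$ factors, up to isotopy, through the union of the other handles. We may thus assume
\[
N=H\cup k,
\]
where $H$ is a $1$-handlebody on the marking and $k$ is a collection of $2$-handles.

Let $N^{(2)}$ be obtained by attaching to $H$ two parallel copies of $k$. Attaching $3$-handles between corresponding copies gives back $N$. Both inclusions $N\to N^{(2)}$ are sections, up to isotopy, of the resulting embedding $N^{(2)}\to N$. By Lemma \ref{lem_R}(1), they induce homotopic maps on $F$. Therefore:

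\begin{enumerate}
\item[($*$)] Two embeddings of $N$ that are the restrictions of one embedding of $N^{(2)}$ induce homotopic maps on $F$.
\end{enumerate}

Push $N$ slightly into itself away from the marking. Let $L_0,L_1,L_2\subset\partial H$ be three parallel copies of the framed attaching link of $k$. Let $\gamma\subset\partial H$ be a framed parallel of the core of $\tau$, just outside $\tau$. The links $L_0$ and $L_1$ bound disjoint parallel copies $k_0$ and $k_1$ of the cores of $k$.

The exterior of $H$ in $N$ is simply connected, and spanning classes lift to it by general position. The components of $L_2\cup\gamma$ bound framed immersed discs there. For $\gamma$, this uses the hypothesis, together with local cusps. Let $m$ be the number of these discs. In $N\bs W^m$, take the connected sum of each disc with $S^2\times\mathrm{pt}$ in its own new summand. The spheres $\mathrm{pt}\times S^2$ are disjoint framed geometric duals for these discs, and they miss $k_0\cup k_1$.

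Tube into parallel copies of the duals to remove all intersections and self-intersections among these discs \cite{Nor69}. We obtain disjoint framed embedded discs $k_2$ and $k_\gamma$, bounded by $L_2$ and $\gamma$. Next remove the points of $k_1\cap k_2$ by tubing $k_1$ into further copies of the duals, along arcs in $k_2$ that avoid $k_0$. Now
\[
k_0\cap k_1=k_1\cap k_2=k_2\cap k_\gamma=\emptyset.
\]
Thickening $H\cup k_i$ gives embeddings $\iota_i\colon N\to N\bs W^m$ for $i=0,1,2$. The first is isotopic to the inclusion. By ($*$), all three induce homotopic maps on $F$. The last extends over $N\cup h_0$ by means of $k_\gamma$, so it induces a null-homotopic map by Lemma \ref{lem_R}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_parallel}]
Choose disjoint balls $\beta_1,\beta_2,\dots$ in $\partial N\setminus\tau$. Given $m_1,\dots,m_c$, let $m_{c+1}$ be the integer provided by Lemma \ref{lem_stable}. By Proposition \ref{prop_stabilization}, applied to each $N\cup h_I$, and by (D1), the diagram $J\mapsto R(N\bs W_J)$ satisfies descent. Our choice of the $m_j$ gives the other hypothesis of (D3). Hence $R(N)\simeq*$.
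\end{proof}

\section{Proof of the main theorems}\label{sec_main}

\begin{proof}[Proof of Theorem \ref{thm_emb}]
The manifold $X$ is obtained from $N$ by attaching handles of index at least $2$, so it is simply connected. We show that $E(P,X)\simeq*$ by induction on the number of $2$-handles of $P$. If there are none, this is Lemma \ref{lem_arcs}.

Otherwise write $P=P'\cup k$, where $k=D^2\times D^2$ is a $2$-handle with core $D^2\times0$. Let $k_J$ be obtained from $k$ by removing $d_j\times D^2$ for $j\in J$, and let $P_J=P'\cup k_J$. The exterior of $P_J$ is $N\cup h_J$, where $\tau=D^2\times S^1\subset\partial N$. This exterior is simple, and it is not spin if $N$ is not. For $J\ne\emptyset$, the manifold $P_J$ is obtained from $P'$ by attaching $|J|-1$ handles of index one. So $E(P_J,X)\simeq*$ by induction. By (D4), it remains to show that $\Emb^{sc}(P_J,X)$ satisfies descent.

Let $X'=N\cup k$ be the exterior of $P'$. It is simple. There is a fiber sequence
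\[
\Emb^{sc}(k_J,X')\to\Emb^{sc}(P_J,X)\to\Emb^{sc}(P',X)
\]
with constant base, so it suffices to treat the fiber.

The framed core of $\tau$ has an even spanning class in $N$. If $N$ is not spin, this can be arranged by adding an odd class. If $N$ is spin, it holds because $X'\subset X$ is spin. So Proposition \ref{prop_parallel} applies, and the diagram
\[
\widetilde E_J=\fib\big(B(N\cup h_J)\to B(X')\big)
\]
satisfies descent. The space $\widetilde E_J$ is a covering of the base component of $\Emb^{sc}(k_J,X')$, with fiber
\[
\Gamma_J=\ker\big(\pi_0\Homeo_\partial(N\cup h_J)\to\pi_0\Homeo_\partial(X')\big).
\]
The group $\Gamma_\emptyset$ is trivial by \eqref{eqn_injective}. The groups $\Gamma_{\{j\}}$ are trivial because $N\cup h_j\subset X'$ is an isotopy equivalence. Hence $\holim_{J\neq\emptyset}\Gamma_J\simeq*$. It follows that
\begin{equation}\label{eqn_restriction}
\Emb^{sc}(k,X')\to\holim_{J\ne\emptyset}\Emb^{sc}(k_J,X')
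\end{equation}
has contractible fiber when restricted to the base component of the source.

Finally, no other component meets the fiber of \eqref{eqn_restriction}. Since $k=k_{\{1\}}\cup k_{\{2\}}$, an embedding in this fiber is homotopic to the inclusion relative to the attaching region. By (F3), it lies in the base component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_homeo}]
Injectivity on $\pi_0$ follows from (F2), since $T_\infty\Emb(P,X)$ maps to $\Map(P,X)$ and $H_2(X)\cong H_2(X,\partial X)$. The exterior of $P$ is a $4$-ball. By isotopy extension and the Alexander trick, $\Homeo_0(X)$ is equivalent to the base component $\Emb_0(P,X)$. Set
\[
E_0(Y)=\fib\big(\Emb_0(P,Y)\to T_\infty\Emb(P,Y)\big).
\]
We need to show that $E_0(X)\simeq*$. The manifold $P$ may have no handle decomposition, so we stabilize once more.

Let $m=b_2(X)$. If $m=0$, then $X$ is a ball and the claim is clear. Otherwise take $m_j=m$ for all $j$, choose the $\beta_j$ away from $\partial_0P$, and let $Y_J=X\bs W_J$. By \eqref{eqn_injective},
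\[
\Emb_0(P,Y_J)\simeq\fib\big(B(D^4\bs W_J)\to B(Y_J)\big).
\]
Proposition \ref{prop_stabilization} and Lemma \ref{lem_target} therefore show that $E_0(Y_J)$ satisfies descent.

Since $X$ is spin, Freedman's classification \cite{Fre82} gives $X\bs\overline X\cong W^m$, where $\overline X$ has the opposite orientation. In particular, $\overline X$ embeds in $W^m$, and $P\bs\overline X$ is a $2$-handlebody. Embedding calculus is natural for gluing along the boundary and for restriction \cite{KK24b}. So, naturally in $J\subset\{1,\dots,c\}$, the stabilization map factors up to homotopy as
\[
E_0(Y_J)\to E_0(P\bs\overline X,\,Y_J\bs\overline X)\to E_0(Y_J\bs\overline X)\to E_0(Y_{J\cup\{c+1\}}).
\]
The second term is the analogue of $E_0$ with source $P\bs\overline X$. The first map extends by the identity of $\overline X$, and the second restricts to $P$. The exterior of $P\bs\overline X$ is $D^4\bs W_J$, so the second term is contractible by Theorem \ref{thm_emb}. Now (D3) gives $E_0(X)\simeq*$.
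\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_finite}]
Write $T_k=T_k\Emb(P,X)$. The manifold $X$ is homotopy equivalent to a finite wedge of $2$-spheres, and its tangent microbundle is trivial. The first stage is the space of microbundle maps, so $T_1\simeq\Map_*(X,X\times\Top(4))$. Hence
\[
\pi_jT_1\cong H^2(X;\pi_{j+2}X)\oplus H^2(X;\pi_{j+2}\Top(4)).
\]
The first summand is finitely generated. The second is finitely generated for $j\le2$, since $\Top(4)/O(4)\to\Top/O$ is $5$-connected \cite[Theorem 8.7A]{FQ90}. Let $\Theta$ be the fiber of $\Homeo_0(X)\to T_1$. For the first assertion, it suffices to show that $\pi_j\Theta$ is finitely generated for $j\ge1$.

Let $\Theta_k$ be the fiber of $T_k\to T_1$. The $k$-th layer of the tower is a space of sections over the unordered configuration space of $k$ points in $P$, prescribed near the diagonals and near $\partial_0P$ \cite{Wei99,KK24b}. This pair has finitely generated cohomology, in a bounded range of degrees, with any finitely generated system of $\Sigma_k$-coefficients. The fiber of the section problem is the total fiber of a cube of configuration spaces of $X$. It is simply connected and has finitely generated homotopy groups. By obstruction theory, $\pi_j\Theta_k$ is polycyclic for all $j\ge1$.

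By Theorem \ref{thm_homeo}, there are exact sequences
\[
1\to{\lim_k}^1\,\pi_{j+1}\Theta_k\to\pi_j\Theta\to\lim_k\pi_j\Theta_k\to1.
\]
The group $\pi_j\Theta$ is countable, because $\Homeo_\partial(X)$ and $\Top(4)$ have countable homotopy groups; this follows from local contractibility \cite{EK71}. The $\lim^1$ of a tower of countable groups is trivial or uncountable \cite{Gra66}, so it vanishes here. The inverse limit is a countable, completely metrizable group. By the Baire category theorem it is discrete, so it injects into some $\pi_j\Theta_k$. A subgroup of a polycyclic group is finitely generated, and the first assertion follows.

For the second assertion, let $X$ be the complement of an open ball in $M$. There is a fiber sequence
\[
\Homeo_\partial(X)\to\Homeo(M)\to\Emb(D^4,M).
\]
The base is equivalent to a $\Top(4)$-bundle over $M$. We have seen that $\pi_1$ and $\pi_2$ are finitely generated for both the fiber and the base, so the same holds for $\Homeo(M)$.
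\end{proof}

\begin{thebibliography}{GGHKP}

\bibitem[Bar23]{Bar23} D. Baraglia, \emph{Non-trivial smooth families of K3 surfaces}, Math. Ann. 387 (2023).

\bibitem[Cas86]{Cas86} A. Casson, \emph{Three lectures on new infinite constructions in 4-dimensional manifolds}, in \`A la recherche de la topologie perdue, Progr. Math. 62, 1986.

\bibitem[CK26]{CK26} J. C. Cha and B. Kim, \emph{Smoothing topological isotopy of surfaces in 4-manifolds with a boundary geometric dual}, arXiv:2609.28598.

\bibitem[EK71]{EK71} R. Edwards and R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[Fre82]{Fre82} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[FQ90]{FQ90} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Gab21]{Gab21} D. Gabai, \emph{Self-referential discs and the light bulb lemma}, Comment. Math. Helv. 96 (2021).

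\bibitem[GGHKP]{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

\bibitem[GRW23]{GRW23} S. Galatius and O. Randal-Williams, \emph{The Alexander trick for homology spheres}, arXiv:2308.15607.

\bibitem[Goo03]{Goo03} T. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003).

\bibitem[GK15]{GK15} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem[GW99]{GW99} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).

\bibitem[Gra66]{Gra66} B. Gray, \emph{Spaces of the same $n$-type, for all $n$}, Topology 5 (1966).

\bibitem[HV17]{HV17} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Joh95]{Joh95} B. Johnson, \emph{The derivatives of homotopy theory}, Trans. Amer. Math. Soc. 347 (1995).

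\bibitem[KnK]{KnK} B. Knudsen and A. Kupers, \emph{Embedding calculus and smooth structures}, arXiv:2006.03109.

\bibitem[KT24]{KT24} D. Kosanovi\'c and P. Teichner, \emph{A space level light bulb theorem in all dimensions}, Comment. Math. Helv. 99 (2024).

\bibitem[KK24a]{KK24a} M. Krannich and A. Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).

\bibitem[KK24b]{KK24b} M. Krannich and A. Kupers, \emph{Infinity-operadic foundations for embedding calculus}, arXiv:2409.10991.

\bibitem[LXZ26]{LXZ26} J. Lin, Y. Xie and B. Zhang, \emph{The Dax isomorphism for topological 4-manifolds}, arXiv preprint, September 2026.

\bibitem[Mat71]{Mat71} J. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).

\bibitem[McD80]{McD80} D. McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. 55 (1980).

\bibitem[Nor69]{Nor69} R. Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. 7 (1969).

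\bibitem[OP25]{OP25} P. Orson and M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, J. Differential Geom. (2025).

\bibitem[Per86]{Per86} B. Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Topology 25 (1986).

\bibitem[PRT]{PRT} M. Powell, A. Ray and P. Teichner, \emph{The 4-dimensional disc embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem[Qui86]{Qui86} F. Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. 24 (1986).

\bibitem[Rap17]{Rap17} G. Raptis, \emph{On Serre microfibrations and a lemma of M. Weiss}, Glasg. Math. J. 59 (2017).

\bibitem[SS15]{SS15} S. Sam and A. Snowden, \emph{Stability patterns in representation theory}, Forum Math. Sigma 3 (2015).

\bibitem[ST14]{ST14} R. Schneiderman and P. Teichner, \emph{Pulling apart 2-spheres in 4-manifolds}, Doc. Math. 19 (2014).

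\bibitem[Sto93]{Sto93} R. Stong, \emph{Uniqueness of $\pi_1$-negligible embeddings in 4-manifolds: a correction to Theorem 10.5 of Freedman and Quinn}, Topology 32 (1993).

\bibitem[Thu74]{Thu74} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem[Wei99]{Wei99} M. Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. 3 (1999).

\end{thebibliography}

\end{document}
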